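\documentclass[11pt]{amsart}
\usepackage[text={420pt,660pt},centering]{geometry}
\usepackage{amssymb,mathtools,mathrsfs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\subset}{\subseteq}
\renewcommand{\bar}{\overline}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\mcl}{\mathcal}
\newcommand{\msf}{\mathsf}
\newcommand{\sS}{\mathscr{S}}
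\newcommand{\fR}{\mathfrak{R}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Overlaps of non-convex spin glasses]{Convergence of the overlaps\\ for non-convex multi-species spin glasses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study mean-field spin glasses with several species of $\pm1$ spins whose covariance need not be convex, such as the bipartite Sherrington--Kirkpatrick model. The overlaps of these models have so far been described only after modifying the energy, and along subsequences. We show that neither is needed. If the species are coupled and the external field is zero, then the whole array of overlaps converges in law, at every temperature. Up to the sign symmetries of the model, the limit is a Ruelle cascade shared by all the species, and its order parameter is the unique maximizer in the variational formula for the free energy. Convergence also holds for almost every external field. In particular, ultrametricity, synchronization and simultaneous replica-symmetry breaking become statements about the Gibbs measure itself.
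\end{abstract}

\maketitle

\section{Introduction}

A spin glass with several species is called non-convex when the covariance of its energy is not a convex function of the overlaps. The basic example is the bipartite Sherrington--Kirkpatrick (SK) model. For $\pm1$ spins, the limit free energy of these models was found recently \cite{CIM26,BM}. Less is known about their Gibbs measures. The available descriptions of the overlaps \cite{CM25,Chen,EK} hold along subsequences, and after a perturbation or an auxiliary cascade field has been added to the energy. These restrictions carry over to the physical interpretation of the theorem of Chen and Mourrat \cite{CM24} on simultaneous replica-symmetry breaking (RSB). The purpose of this paper is to determine the limit of the overlaps in the model itself.

Let $\sS$ be a finite set with at least two elements. For each $N$, let $(I_{N,s})_{s\in\sS}$ be a partition of $\{1,\dots,N\}$, and assume that $\lambda_{N,s}=|I_{N,s}|/N$ converges to some $\lambda_s\in(0,1)$. The overlap of $\sigma,\sigma'\in\{-1,1\}^N$ is the vector
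\[
R(\sigma,\sigma')=\Big(\frac1N\sum_{i\in I_{N,s}}\sigma_i\sigma_i'\Big)_{s\in\sS}.
\]
Products, squares and absolute values of overlaps are taken coordinatewise. For $\bn\in\Z_+^\sS$, we write $x^\bn=\prod_s x_s^{\bn_s}$ and $|\bn|=\sum_s\bn_s$, and we denote the canonical basis by $(\be_s)$. Let
\begin{equation}\label{e.xi}
\xi(x)=\sum_{\bn\neq0}\xi_\bn x^\bn,\qquad \xi_\bn\ge0,
\end{equation}
be a power series that converges everywhere, and set $\mcl M=\{\bn:\xi_\bn>0\}$. Let $H_N$ be the centered Gaussian field with covariance
\[
\E[H_N(\sigma)H_N(\sigma')]=N\xi(R(\sigma,\sigma')).
\]
The temperature is absorbed in $\xi$, and no convexity is assumed. The bipartite SK model is the case $\xi(x)=\beta^2x_1x_2$. Given $h\in\R^\sS$, the Gibbs measure and the free energy are
\[
G_N(\sigma)=\frac1{Z_N}\exp\Big(H_N(\sigma)+\sum_{s\in\sS}h_s\sum_{i\in I_{N,s}}\sigma_i\Big),\qquad F_N(\xi,h)=\frac1N\E\log Z_N.
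\]
We write $\la\cdot\ra_{\xi,h}$ for the average over independent samples $(\sigma^l)_{l\ge1}$ from $G_N$, called replicas. We set $R_{l,l'}=R(\sigma^l,\sigma^{l'})$, with coordinates $R^s_{l,l'}$.

By \cite{CIM26,BM}, the free energy $F_N(\xi,h)$ has a limit $F(\xi,h)$. This limit is convex in $h$, and is therefore differentiable at almost every $h$. It is always differentiable at $h=0$. Indeed, the law of $H_N$ is invariant under the flip of any spin, so $\sigma^1$ is uniformly distributed under $\E\la\cdot\ra_{\xi,0}$, and two applications of Jensen's inequality give
\[
0\le F(\xi,h)-F(\xi,0)\le\sum_s\lambda_s\log\cosh h_s.
\]

We now introduce the objects that describe the limit. Let $\mcl Q$ be the set of bounded, increasing (in the weak sense), right-continuous paths $r:[0,1)\to\R_+$, extended to $1$ by continuity. Let $\fR$ be the continuous Ruelle cascade of \cite[Section~4]{CM25}. It is a random probability measure on the unit sphere of a Hilbert space, whose scalar product is written $\wedge$. If $(\alpha^l)_{l\ge1}$ are independent samples from $\fR$, then the array $(\alpha^l\wedge\alpha^{l'})$ is ultrametric, and $\alpha^1\wedge\alpha^2$ is uniform on $[0,1]$ after averaging over $\fR$. For $r\in\mcl Q$, let $w^r$ be the centered Gaussian process with covariance $r(\alpha\wedge\alpha')$. For $p,q\in\mcl Q^\sS$, we set
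\begin{gather*}
\psi(q)=\sum_{s\in\sS}\lambda_s\Big(q_s(1)-\E\log\int\cosh\big(\sqrt2w^{q_s}(\alpha)+h_s\big)\,\d\fR(\alpha)\Big),\\
\mcl J(q,p)=\psi(q)-\int_0^1p\cdot q+\frac12\int_0^1\xi(p).
\end{gather*}
This is the Hamilton--Jacobi functional of \cite[Section~6]{CM24}, at time $\frac12$ and without enrichment. Its critical points correspond to the solutions of
\begin{equation}\label{e.crit}
p=\partial_q\psi\big(\tfrac12\nabla\xi(p)\big).
\end{equation}

Since the overlaps of two independent SK models are independent, some coupling between the species is needed. Our first assumption is that
\begin{equation}\label{e.connected}
\begin{gathered}
\text{the graph on $\sS$ in which two species are adjacent}\\
\text{when they occur in a common monomial of $\xi$ is connected.}
\end{gathered}
\end{equation}
For $S\subset\sS$, let $T(S)=\{s:\ h_s\neq0\text{ or }\partial_s\xi(\one_S)>0\}$. If two configurations overlap only on the species in $S$, then $T(S)$ is the set of species on which the fields they feel have a common component. Our second assumption is that
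\begin{equation}\label{e.nofixed}
\text{no nonempty proper subset $S$ of $\sS$ satisfies $T(S)=S$.}
\end{equation}
Both assumptions hold in each of the following cases.
\begin{enumerate}
\item[(a)] Write $s\to s'$ if $\xi$ contains a monomial $x_{s'}x_s^n$ with $n\ge1$; this is the notion of ``$s$-to-$s'$ coupled'' in \cite{CM24}. Every species is linked to every other by a chain of such arrows. This covers all multi-species SK models with a connected interaction graph, with arbitrary additional terms.
\item[(b)] The field is zero and $\xi$ is a single monomial involving all the species.
\item[(c)] Assumption \eqref{e.connected} holds and no $h_s$ vanishes.
\end{enumerate}
Finally, the energy is unchanged if we flip the species according to an element of the group
\[
\Gamma=\big\{\eps\in\{-1,1\}^\sS:\ \eps^\bn=1\text{ for all }\bn\in\mcl M,\text{ and }\eps_s=1\text{ whenever }h_s\ne0\big\}.
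\]

\begin{theorem}[Convergence of the overlaps]\label{t.main}
Assume \eqref{e.connected} and \eqref{e.nofixed}, and that $F(\xi,\cdot)$ is differentiable at $h$, as is the case for $h=0$. There exists $p\in\mcl Q^\sS$ satisfying \eqref{e.crit} such that, under $\E\la\cdot\ra_{\xi,h}$,
\[
(R_{l,l'})_{l\ne l'}\ \xrightarrow[N\to\infty]{\mathrm{law}}\ \big(\eps^l\eps^{l'}p(\alpha^l\wedge\alpha^{l'})\big)_{l\neq l'},
\]
where $(\eps^l)_{l\ge1}$ are independent and uniform on $\Gamma$, and independent of $(\alpha^l)_{l\ge1}$.
\end{theorem}

Equation \eqref{e.crit} may have many solutions. In zero field, we can say which one is selected. In this case, Chen, Issa and Mourrat \cite[Theorem~1.1]{CIM26} proved that
\begin{equation}\label{e.hopf}
F(\xi,0)=\log2+\tfrac12\xi(\lambda)-\sup_{p\in\mcl Q^\sS}\inf_{q\in\mcl Q^\sS}\mcl J(q,p).
\end{equation}

\begin{theorem}[Identification of the order parameter]\label{t.unique}
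Let $h=0$. For every $\xi$ as in \eqref{e.xi}, the supremum in \eqref{e.hopf} is attained at exactly one path. Under \eqref{e.connected} and \eqref{e.nofixed}, this is the path $p$ of Theorem~\ref{t.main}.
\end{theorem}

For the bipartite SK model in zero field, we have $\Gamma=\{\pm(1,1)\}$, and the two theorems give the limit law of the overlap array for every temperature and every ratio between the sizes of the two layers.

Extending results of Bates and Sohn \cite{BS} on convex spherical models, Chen and Mourrat \cite[Theorem~6.2]{CM24} showed that if $p$ solves \eqref{e.crit} and $s\to s'$, then $p_s(u)<p_s(v)$ implies $p_{s'}(u)<p_{s'}(v)$, for all $0<u<v<1$. Together with Theorem~\ref{t.main}, this gives the following.

\begin{corollary}[Simultaneous RSB for the Gibbs measure]\label{c.sim}
In case \textup{(a)}, assume that $F(\xi,\cdot)$ is differentiable at $h$, and let $R$ have the limit law of $R_{1,2}$. For all $s,s'\in\sS$, the variable $|R^{s'}|$ is almost surely a strictly increasing function of $|R^s|$. In particular, all the species have the same number of levels of replica-symmetry breaking.
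\end{corollary}

It is observed in \cite{CM24} that the spin-flip symmetry can prevent the unperturbed overlap from converging to the law of a nonnegative path. Under our assumptions, Theorem~\ref{t.main} shows that sign symmetries are the only obstruction. The proof also shows that the limit of $(|R_{l,l'}|)$ is unchanged by vanishing perturbations of $\xi$ and $h$. We do not treat the exceptional fields at which $F(\xi,\cdot)$ is not differentiable, nor general vector spins.

For a single species, the convergence of the overlaps is classical for generic mixtures \cite[Section~3.7]{Pbook}. Aronow and Lopatto \cite{AL} recently established it without genericity for mixed even $p$-spin models, including the SK model. For several species, Panchenko \cite{Pultra,Pmulti} showed that the Ghirlanda--Guerra identities \cite{GG} imply ultrametricity and synchronization, and enforced these identities by a perturbation. In the non-convex setting, the closest result to ours is that of Engler and Ko \cite{EK}. They show that subsequential limits are synchronized when the model is enriched by a macroscopic cascade field with a strictly increasing path. Uniqueness of the order parameter was proved in \cite{AC} for one species and in \cite{CIM25} for convex multi-species models; see also \cite{CS} on spherical models. Our proof of uniqueness combines the concavity property of \cite{AC}, already exploited in \cite{CIM25}, with the convexity property of \cite{CIM26}.

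Let us explain the proof of Theorem~\ref{t.main} for the bipartite model, with coupling matrix $g$ and layers $\sigma=(\sigma_1,\sigma_2)$. Conditionally on one replica $\sigma$, the law of $g$ is strongly log-concave, so Lipschitz functions of $(\sigma,g)$ are self-averaging. Conditional log-concavity, combined with permutation invariance, is a key tool in \cite{Ho,BM}, and is traced in \cite{EK} back to \cite{ALdepth}. If $v_1,v_2$ are Lipschitz vector-valued functions of $(\sigma,g)$, then the self-averaging of $v_1\cdot gv_2$ gives a Ghirlanda--Guerra identity for $(v_1\cdot\sigma_1')(v_2\cdot\sigma_2')$, where $\sigma'$ is another replica. The classical choice $v=\sigma$ only produces the function $\xi(R)$.

Our main observation is that other choices produce every symmetric function of $R$. At the rare sites $i$ where $(gv_2)_i$ is very large, the spin $\sigma'_i$ has the sign of $v_2\cdot\sigma_2'$. The normalized indicator of these sites is thus a new vector $v_1$ with
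\[
v_1\cdot\sigma_1'\simeq\sgn(v_2\cdot\sigma_2').
\]
This operation is nonlinear, and it moves information from one species to the other. By alternating it with linear combinations, we generate a whole algebra of functions. The same construction expresses the law of the overlap through self-averaging quantities that are insensitive to small perturbations of the energy. This is what allows us to deduce the convergence of the overlaps from that of the free energy.

\medskip
\noindent\textbf{Organization of the paper.} Section~\ref{s.prelim} collects known results and a cavity computation. In Section~\ref{s.probes}, we introduce the vectors $v$, which we call probes, and prove the three estimates on which the argument rests. Section~\ref{s.gg} derives the Ghirlanda--Guerra identities from them. Theorem~\ref{t.main} is proved in Section~\ref{s.proof}, and Theorem~\ref{t.unique} in Section~\ref{s.zero}.

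\section{Cascades and cavity computations}\label{s.prelim}

Until the end of Section~\ref{s.proof}, the pair $(\xi,h)$ satisfies the assumptions of Theorem~\ref{t.main}. We write $I_s$ for $I_{N,s}$.

\subsection{Known results}
For Theorem~\ref{t.main}, all that we use from \cite{CIM26,BM} is that $F_N(\xi',h')$ converges for every $\xi'$ as in \eqref{e.xi} and every $h'$, to a limit that depends on the partitions only through $\lambda$.

The function $\psi$ is differentiable on $\mcl Q^\sS$, see \cite[Corollary~5.2]{CM25} and \cite[Lemma~2.2]{CM24}. Its derivative $\hat p=\partial_q\psi(q)$ belongs to $\mcl Q^\sS$, satisfies $\hat p_s\le\lambda_s$, and is characterized as follows. With $X=\sqrt2w^{q_s}+h_s$, we have for every bounded measurable $\kappa$ that
\begin{equation}\label{e.dpsi}
\int_0^1\hat p_s\,\kappa=\lambda_s\E\,\frac{\iint\sinh X(\alpha)\sinh X(\alpha')\,\kappa(\alpha\wedge\alpha')\,\d\fR(\alpha)\,\d\fR(\alpha')}{\big(\int\cosh X\,\d\fR\big)^2}.
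\end{equation}
By \cite[Corollary~2.3]{CM24}, the map $(q,h)\mapsto\hat p$ is continuous when paths are equipped with the $L^1$ norm. Moreover,
\begin{equation}\label{e.lip}
\begin{gathered}
\hat p_s(v)-\hat p_s(u)\le2\big(q_s(v)-q_s(u)\big)\quad\text{for }u\le v,\\
\hat p_s(0)\le2q_s(0)\quad\text{if }h_s=0.
\end{gathered}
\end{equation}
This follows from \cite[Lemmas~5.3, 5.7 and~5.8]{CM24}, since the Hessian $A_r$ appearing there is an averaged variance of a $\pm1$ spin, and so lies in $[0,1]$.

The next statement gathers the ultrametricity and synchronization theorems \cite{Pultra}, \cite[Theorem~4]{Pmulti}, together with Talagrand's positivity principle and the characterization of cascades \cite[Theorems~2.13, 2.16 and~2.17]{Pbook}.

\begin{theorem}[Panchenko]\label{t.pan}
Let $(Q_{l,l'})_{l,l'\ge1}$ be a bounded random array with entries in $\R^d$ and a deterministic diagonal, whose law is invariant under finite permutations of the indices. Suppose that each of its $d$ coordinate arrays is symmetric and positive semidefinite. Suppose also that for every $n\ge2$, the conditional law of $Q_{1,n+1}$ given $(Q_{l,l'})_{l,l'\le n}$ is
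\[
\frac1n\mathrm{Law}(Q_{1,2})+\frac1n\sum_{l=2}^n\delta_{Q_{1,l}}.
\]
Then there is $r\in\mcl Q^d$ such that $(Q_{l,l'})_{l\neq l'}$ has the law of $(r(\alpha^l\wedge\alpha^{l'}))_{l\ne l'}$.
\end{theorem}

\subsection{Approximating sequences}
For a power series $\zeta$ with no constant term, let $\|\zeta\|=\sum_\bn|\bn||\zeta_\bn|$. We call $(\xi^N,h^N)_{N\ge1}$ an \textbf{approximating sequence} if each $\xi^N$ has nonnegative coefficients and no constant term, $\|\xi^N-\xi\|\to0$, and $h^N\to h$. The constant sequence is an example.

Unless stated otherwise, $H_N$, $G_N$ and the bracket $\la\cdot\ra$ without subscript now refer to an arbitrary approximating sequence. Constants $C$ depend neither on $N$ nor on this sequence. Estimates are understood to hold for $N$ sufficiently large, depending on the sequence.

Fix $s\in\sS$ and $i\in I_s$, and let $\rho$ stand for the spins other than $\sigma_i$. We decompose
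\[
H_N(\sigma)=H^\circ(\rho)+\sigma_iZ(\rho).
\]
If $R^\circ$ is the overlap of $\rho$ and $\rho'$, normalized by $N-1$, and $x=\frac{N-1}NR^\circ$, then the fields $H^\circ$ and $Z$ are independent, with respective covariances
\[
\frac N2\Big(\xi^N\big(x+\tfrac{\be_s}N\big)+\xi^N\big(x-\tfrac{\be_s}N\big)\Big)\quad\text{and}\quad\frac N2\Big(\xi^N\big(x+\tfrac{\be_s}N\big)-\xi^N\big(x-\tfrac{\be_s}N\big)\Big).
\]
The second of these is $\partial_s\xi(R^\circ)+o(1)$, uniformly. Up to an additive constant, which does not affect Gibbs measures, the first has the form $(N-1)\widetilde\xi^N(R^\circ)$. The linear map $\xi^N\mapsto\widetilde\xi^N$ preserves the nonnegativity of the coefficients, has norm at most $1$ for $\|\cdot\|$, and converges to the identity on each monomial. Hence the \textbf{cavity system}, with energy $H^\circ$ and field $h^N$, is again given by an approximating sequence, for partitions with the same limit proportions. We denote its Gibbs average by $\la\cdot\ra^\circ$.

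\begin{lemma}[Cavity identity]\label{l.cavity}
Suppose that along a subsequence, the overlap array of the cavity system converges in law to $(R^\circ_{l,l'})$. Given this array, let $(Z^l)_{l\ge1}$ be centered Gaussian variables with covariance $\partial_s\xi(R^\circ_{l,l'})$, and let $D$ be the limit of $D_n=\frac1n\sum_{l\le n}\cosh(Z^l+h_s)$. Along the subsequence, for every continuous $\phi$,
\[
\E\la R^s_{1,2}\,\phi(R_{1,2})\ra\to\lambda_s\E\big[\phi(R^\circ_{1,2})\sinh(Z^1+h_s)\sinh(Z^2+h_s)D^{-2}\big].
\]
\end{lemma}

\begin{proof}
The limit $D$ exists almost surely and in $L^2$, by exchangeability. By the symmetry between the sites of $I_s$, the left side equals
\[
\lambda_s\E\,\frac{\la\phi(R^\circ_{1,2})\sinh(Z(\rho^1)+h_s^N)\sinh(Z(\rho^2)+h_s^N)\ra^\circ}{(\la\cosh(Z(\rho)+h_s^N)\ra^\circ)^2}+o(1).
\]
We replace the average in the denominator by the empirical average over $\rho^1,\dots,\rho^n$. Both averages are at least $1$, and $Z$ is independent of $H^\circ$ and has bounded variance. By the Cauchy--Schwarz inequality, the error is $O(n^{-1/2})$, uniformly in $N$. After integrating $Z$, we obtain up to $o(1)$ the mean of a continuous function of the overlaps of $n$ replicas. It remains to let $N$ and then $n$ tend to infinity.
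\end{proof}

\begin{lemma}[Magnetization]\label{l.mag}
Under $\E\la\cdot\ra$, the magnetization $m_N(\sigma)=R(\sigma,\one)$ converges in probability to $m=\nabla_hF(\xi,h)$. Moreover, $m_s\neq0$ whenever $h_s\ne0$.
\end{lemma}

\begin{proof}
Gaussian interpolation gives $|F_N(\xi^N,\cdot)-F_N(\xi,\cdot)|\le\|\xi^N-\xi\|$. Using also Gaussian concentration, we see that for each $a\in\R^\sS$, the quantity $\frac1N\log\la\exp(Na\cdot m_N)\ra$ converges in probability to $F(\xi,h+a)-F(\xi,h)$. This limit is $a\cdot m+o(|a|)$ as $a\to0$, so the first claim follows from Chernoff's bound.

For $i\in I_s$, we have $\la\sigma_i\ra=\tanh(h_s^N+Y)$, where $2Y=\log\la e^Z\ra^\circ-\log\la e^{-Z}\ra^\circ$. The law of $Y$ is symmetric, and $\E|Y|\le C$ because $\la Z\ra^\circ\le\log\la e^Z\ra^\circ\le\la e^Z\ra^\circ$. If $h_s\neq0$, then the continuous function $y\mapsto\tanh(h_s+y)+\tanh(h_s-y)$ never vanishes, so $\E\la\sigma_i\ra$ stays away from zero.
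\end{proof}

\section{Probes}\label{s.probes}

\subsection{Definitions}
For each $\bn\neq0$, fix a list $s_1,\dots,s_{|\bn|}$ in which each species $s$ appears $\bn_s$ times. We set $\hat\sigma_s=N^{-1/2}(\sigma_i)_{i\in I_s}$ and
\[
\hat\sigma^{\otimes\bn}=\hat\sigma_{s_1}\otimes\dots\otimes\hat\sigma_{s_{|\bn|}}\ \in\ E_\bn=\R^{I_{s_1}}\otimes\dots\otimes\R^{I_{s_{|\bn|}}}.
\]
Let $g=(g^j_\bn)_{j\ge1,\bn\ne0}$ be independent, with $g^j_\bn$ a standard Gaussian element of $E_\bn$. For all approximating sequences at once, we realize the energy as
\begin{equation}\label{e.H}
H_N(\sigma)=\sqrt N\sum_{j\ge1}\sum_{\bn\ne0}\big(2^{-j}\xi^N_\bn\big)^{1/2}\,g^j_\bn\cdot\hat\sigma^{\otimes\bn}.
\end{equation}
Each interaction is split into infinitely many pieces so that an unused piece is always available. The permutations of the sites that preserve each species act orthogonally on $\R^{I_s}$ and on $E_\bn$, and they preserve the joint law of $(\sigma,g)$.

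\begin{definition}[Observables and probes]
A sequence, indexed by $N$, of functions $v(\sigma,g)$ with values in Euclidean spaces is \textbf{regular} if there are a constant $K$ and a finite set $J$ of pairs $(j,\bn)$, both independent of $N$, such that
\[
|v|\le K\quad\text{and}\quad|v(\sigma,g)-v(\sigma',g')|\le KN^{-1/2}\big(|\sigma-\sigma'|+|g_J-g'_J|\big).
\]
Here $g_J=(g^j_\bn)_{(j,\bn)\in J}$, and all norms are Euclidean. An \textbf{observable} is a regular real-valued function that is invariant under the permutations above. An \textbf{$s$-probe} is a regular $\R^{I_s}$-valued function that is equivariant under them.
\end{definition}

Let $\|\cdot\|_{\mathrm{inj}}$ be the injective norm on $E_\bn$, that is, the largest scalar product with a tensor product of unit vectors. A net argument gives $\P(\|g^j_\bn\|_{\mathrm{inj}}>K_\bn\sqrt N)\le e^{-N}$ for some constant $K_\bn$. Let $\bar g^j_\bn$ be the Euclidean projection of $g^j_\bn$ onto the convex set $\{\|\cdot\|_{\mathrm{inj}}\le K_\bn\sqrt N\}$. Then $\E|g_\bn^j-\bar g_\bn^j|\to0$. The projection is $1$-Lipschitz and commutes with the permutations. By multilinearity, contracting $N^{-1/2}\bar g^j_\bn$ with probes in all slots gives an observable, and contracting it with probes in all slots but one gives a probe.

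The \textbf{kernel} of an $s$-probe $v$ is the function
\[
k(\sigma,\sigma')=v(\sigma,g)\cdot\hat\sigma'_s.
\]
It is bounded, and it changes by $O(N^{-1/2})$ when one spin of $\sigma'$ is flipped. We write $k_{l,l'}=k(\sigma^l,\sigma^{l'})$, and we denote by $\mcl K_s$ the vector space of kernels of $s$-probes. It contains $R^s(\sigma,\sigma')$ and $m_{N,s}(\sigma')$. Let $\mcl K^\bn$ be the span of the products having $\bn_s$ factors in $\mcl K_s$ for each $s$, with $\mcl K^0=\R$. We define
\begin{equation}\label{e.YZ}
\mcl Y_s=\sum_{\bn\in\mcl M,\ \bn_s\ge1}\mcl K^{\bn-\be_s},\qquad\mcl Z=\sum_{\bn\in\mcl M}\mcl K^\bn,
\end{equation}
where only finite sums are allowed. The product of an element of $\mcl K_s$ and an element of $\mcl Y_s$ belongs to $\mcl Z$.

\subsection{Self-averaging}

\begin{lemma}[Concentration of observables]\label{l.conc}
For every observable $O$, there are real numbers $(c_N)$ such that $\E\la|O-c_N|\ra\to0$ for every approximating sequence.
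\end{lemma}

We stress that $(c_N)$ is the same for all approximating sequences.

\begin{proof}
Let $H_N^*$ and $Z_N^*$ be the energy and the partition function for $(\xi,h)$. At fixed $N$, the quantities $O$, $H_N$ and $H_N^*$ only depend on a finite-dimensional projection of $g$, so we may treat $g$ as a finite-dimensional standard Gaussian vector.

Let $\pi_\sigma$ be the conditional law of $g$ given $\sigma^1=\sigma$. Its density with respect to the Gaussian law is $G_N(\sigma)/\E G_N(\sigma)$, which is proportional to $\exp(H_N(\sigma)-\log Z_N)$. This function of $g$ is log-concave, since $H_N$ is linear in $g$ and $\log Z_N$ is convex. Hence $\pi_\sigma$ satisfies the Poincar\'e inequality with constant $1$, and the transport inequality $W_2(\cdot,\pi_\sigma)^2\le2\,\mathrm{Ent}(\cdot\,|\,\pi_\sigma)$; see \cite[Chapters~4 and~9]{BGL}. In particular,
\begin{equation}\label{e.var}
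\mathrm{Var}_{\pi_\sigma}\big(O(\sigma,\cdot)\big)\le C/N.
\end{equation}
The density of $\pi_\sigma$ is at most $e^{CN}$, because $G_N\le1$ and $\E G_N(\sigma)\ge\exp(\E\log G_N(\sigma))\ge e^{-CN}$.

Fix configurations $\sigma^*$ with $m_N(\sigma^*)\to m$. Let $\pi^*$ be the conditional law of $g$ given $\sigma^1=\sigma^*$ in the model $(\xi,h)$, which has the same properties as $\pi_\sigma$, and set $c_N=\int O(\sigma^*,g)\,\d\pi^*$. By Lemma~\ref{l.mag} and \eqref{e.var}, it suffices to show that for every $\delta\in(0,1)$ and every $\sigma$ such that $m_N(\sigma)$ is within distance $\delta$ of $m_N(\sigma^*)$,
\begin{equation}\label{e.means}
\Big|\int O(\sigma,g)\,\d\pi_\sigma-c_N\Big|\le C\delta^{1/4}.
\end{equation}
The left side is unchanged if we permute $\sigma$ within the species, so we may assume that $|\sigma-\sigma^*|^2\le C\delta N$.

The density $\d\pi_\sigma/\d\pi^*$ is proportional to $e^\Delta$, where
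\[
\Delta=H_N(\sigma)-H_N^*(\sigma^*)-\log Z_N+\log Z_N^*.
\]
Let $X$ be the largest absolute value among the $2^N+1$ variables $H_N^*(\sigma)-H_N^*(\sigma^*)$ and $H_N(\tau)-H^*_N(\tau)$, $\tau\in\{-1,1\}^N$. Then $|\Delta|\le3X+\delta N$. Under the Gaussian law, these variables are centered Gaussians with variance at most $C\delta N$, so $\E\exp(X/\sqrt\delta)\le e^{CN}$. By Jensen's inequality and the bound on the densities, the mean of $X$ under $\pi_\sigma$ or $\pi^*$ is at most $C\sqrt\delta N$. Therefore,
\[
W_2(\pi_\sigma,\pi^*)^2\le2\,\mathrm{Ent}(\pi_\sigma\,|\,\pi^*)\le2\int\Delta\,\d\pi_\sigma-2\int\Delta\,\d\pi^*\le C\sqrt\delta N.
\]
The regularity of $O$ now gives \eqref{e.means}.
\end{proof}

\begin{lemma}[Ghirlanda--Guerra identities for kernels]\label{l.ggk}
For every $k\in\mcl Z$, there are real numbers $(c_N)$ such that for every approximating sequence, every $n\ge1$, and all deterministic functions $f=f_N(\sigma^1,\dots,\sigma^n)$ with $|f|\le1$,
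\[
n\E\la fk_{1,n+1}\ra-\sum_{l=2}^n\E\la fk_{1,l}\ra-c_N\E\la f\ra\to0.
\]
\end{lemma}

\begin{proof}
By linearity, we may assume that $k(\sigma,\sigma')=u(\sigma,g)\cdot(\hat\sigma')^{\otimes\bn}$, where $\bn\in\mcl M$ and $u$ is a tensor product of probes. Choose $j$ such that $u$ does not depend on $g^j_\bn$. The coefficient $a_N=(2^{-j}\xi_\bn^N)^{1/2}$ converges to $a=(2^{-j}\xi_\bn)^{1/2}>0$. Gaussian integration by parts in $g^j_\bn$ gives
\[
\frac1{a_N\sqrt N}\E\la f\,g^j_\bn\cdot u(\sigma^1,g)\ra=\sum_{l=1}^n\E\la fk_{1,l}\ra-n\E\la fk_{1,n+1}\ra.
\]
Consequently,
\[
n\E\la fk_{1,n+1}\ra-\sum_{l=2}^n\E\la fk_{1,l}\ra=\E\la f\,O(\sigma^1,g)\ra+o(1),
\]
where $O=k(\sigma,\sigma)-a^{-1}N^{-1/2}\bar g^j_\bn\cdot u$ is an observable. We conclude with Lemma~\ref{l.conc}.
\end{proof}

\subsection{Sites with a large field}
The next lemma is the source of new probes. It says that the sign of an element of $\mcl Y_s$ is approximately a kernel.

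\begin{lemma}[Detection of signs]\label{l.sign}
Let $y\in\mcl Y_s$ and $\eta>0$. There is $k\in\mcl K_s$ with $|k|\le1$ such that, for every approximating sequence,
\[
\limsup_{N\to\infty}\E\big\la|y_{1,2}|-k_{1,2}\,y_{1,2}\big\ra\le\eta.
\]
\end{lemma}

\begin{proof}
We construct a weight for each site, study one weighted site, and then average over the sites. We use a parameter $\theta\ge1$, on which the constants $C$ do not depend.

\textit{Step~1.} Write $y$ as a finite sum $\sum_by_b$, where $y_b\in\mcl K^{\bn_b-\be_s}$ is a multiple of a product of kernels and $\bn_b\in\mcl M$. Let $J$ be a finite set such that all the probes involved depend on $g$ only through $g_J$. For $i\in I_s$, we take the tensor product of the probes of $y_b$ with the $i$-th basis vector of $\R^{I_s}$, placed in a fixed slot. This gives $u_{b,i}=u_{b,i}(\sigma,g_J)\in E_{\bn_b}$ such that
\[
u_{b,i}\cdot\hat\tau^{\otimes\bn_b}=N^{-1/2}\tau_i\,y_b(\sigma,\tau).
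\]
Choose distinct integers $j_b$ with $(j_b,\bn_b)\notin J$, let $a_b=(2^{-j_b}\xi_{\bn_b})^{1/2}$, and set
\[
z_i=\sum_ba_b^{-1}g^{j_b}_{\bn_b}\cdot u_{b,i},\qquad V=\sum_ba_b^{-2}|u_{b,i}|^2,\qquad W_i=\exp\big(\theta z_i-\tfrac12\theta^2V\big).
\]
The quantity $V$ does not depend on $i$ and is an observable. For fixed $\sigma$ and conditionally on $g_J$, the variable $z_i$ is a centered Gaussian with variance $V$. By \eqref{e.H}, its conditional covariance with $H_N(\tau)$ is $\tau_i\,y^N(\sigma,\tau)$, where
\[
y^N=\sum_b\big(\xi^N_{\bn_b}/\xi_{\bn_b}\big)^{1/2}y_b=y+o(1)\quad\text{uniformly}.
\]

Fix $i\in I_s$, and let $G^\sigma$ be the probability measure with
\[
G^\sigma(\tau)\ \propto\ G_N(\tau)\exp\big(\theta\tau_i\,y^N(\sigma,\tau)\big).
\]
We write $(\sigma,\sigma')$ for $(\sigma^1,\sigma^2)$, and evaluate $W_i$ at $\sigma$. By the Cameron--Martin formula applied conditionally on $g_J$, every bounded function $\Psi$ of $(g_J,\sigma,\sigma')$ satisfies
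\begin{equation}\label{e.cm}
\E\la W_i\Psi\ra=\E\sum_{\sigma,\sigma'}G^\sigma(\sigma)G^\sigma(\sigma')\Psi.
\end{equation}
The ratio $G^\sigma/G_N$ lies between $e^{-C\theta}$ and $e^{C\theta}$. Setting $w_N=\E\la W_i\ra$, which does not depend on $i$, and using \eqref{e.cm} also with $2\theta$ in place of $\theta$, we get
\begin{equation}\label{e.w}
w_N\ge e^{-C\theta}\quad\text{and}\quad\E\la W_i^2\ra\le e^{C\theta^2}.
\end{equation}

\textit{Step~2.} We show that
\begin{equation}\label{e.onesite}
\E\big\la W_i\,(|y|-\sigma_i'y)\big\ra\le C\theta^{-1/2}w_N.
\end{equation}
Let $\widetilde\E$ be the expectation for the probability measure on $(g,\sigma,\sigma')$ given by
\[
w_N^{-1}G^\sigma(\sigma)G^\sigma(\sigma')\,\P(\d g).
\]
Its density with respect to $\E\la\cdot\ra$ is at most $e^{C\theta}$. Let $\sigma''$ be $\sigma'$ with its $i$-th spin flipped, and let $d=H_N(\sigma'')-H_N(\sigma')$. Under $\widetilde\E$ and given $(g,\sigma)$, the law of $\sigma'$ is $G^\sigma$. Hence the ratio $G^\sigma(\sigma'')/G^\sigma(\sigma')$ has mean $1$. The logarithm of this ratio is
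\[
d-2h_s\sigma_i'-2\theta\sigma_i'y+o(1),
\]
uniformly as $N\to\infty$. Since $\max(x,0)\le e^x$ and $|y|-\sigma_i'y=\max(-2\sigma_i'y,0)$, we deduce that
\begin{equation}\label{e.flip}
\theta\,\widetilde\E\big[|y|-\sigma_i'y\big]\le C+\widetilde\E|d|.
\end{equation}
For fixed $\sigma'$, the variable $d$ is a centered Gaussian under $\P$. Its variance and its covariances with all the $H_N(\tau)$ are bounded by $C$, because $\|\xi^N\|\le C$. The Cameron--Martin formula therefore gives $\E\la e^{\pm\sqrt\theta\,d}\ra\le e^{C\theta}$. By Jensen's inequality and the bound on the density,
\[
\sqrt\theta\,\widetilde\E|d|\le\log\widetilde\E e^{\sqrt\theta|d|}\le C\theta.
\]
Together with \eqref{e.flip} and \eqref{e.cm}, this proves \eqref{e.onesite}.

\textit{Step~3.} By \eqref{e.w}, we can fix $M=M(\theta)$ such that $\E\la\min(W_i,M)\ra\ge w_N/2$, and $\kappa=\kappa(\theta)>0$ such that $\kappa\le\lambda_sw_N/6$. Let $\bar z_i$ be $z_i$ with each $g^{j_b}_{\bn_b}$ replaced by $\bar g^{j_b}_{\bn_b}$, and set
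\[
\bar W_i=\min\big(\exp(\theta\bar z_i-\tfrac12\theta^2V),M\big),\qquad B=\frac1N\sum_{i\in I_s}\bar W_i.
\]
The vector $N^{-1/2}(\bar z_i)_{i\in I_s}$ is a probe, and the map $x\mapsto\min(e^x,M)$ is bounded and Lipschitz. It follows that $N^{-1/2}(\bar W_i)_{i\in I_s}$ is a probe and that $B$ is an observable. Hence
\[
k(\sigma,\sigma')=\frac1{N\max(B,\kappa)}\sum_{i\in I_s}\bar W_i\,\sigma_i'
\]
belongs to $\mcl K_s$, and $|k|\le1$.

We have $\E\la B\ra\ge\lambda_sw_N/3$. By Lemma~\ref{l.conc}, with probability tending to one, we have $B\ge\lambda_sw_N/6$ and $\bar z=z$. On this event,
\[
|y|-ky\le\frac6{\lambda_sw_N}\cdot\frac1N\sum_{i\in I_s}W_i\,(|y|-\sigma_i'y).
\]
By \eqref{e.onesite}, we get $\limsup_N\E\la|y|-ky\ra\le C\theta^{-1/2}$. It remains to take $\theta$ large.
\end{proof}

\section{The Ghirlanda--Guerra identities}\label{s.gg}

A function $\phi$ on $\R^\sS$ is called \textbf{invariant} if $\phi(\eps x)=\phi(x)$ for all $\eps\in\Gamma$. This section is devoted to the following result.

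\begin{proposition}[Identities and stability]\label{p.gg}
Let $\phi$ be continuous and invariant. For every approximating sequence, every $n\ge1$, and all deterministic functions $f=f_N(\sigma^1,\dots,\sigma^n)$ with $|f|\le1$,
\begin{equation}\label{e.gg}
n\E\la f\phi(R_{1,n+1})\ra-\sum_{l=2}^n\E\la f\phi(R_{1,l})\ra-\E\la f\ra\,\E\la\phi(R_{1,2})\ra_{\xi,h}\to0.
\end{equation}
\end{proposition}

The last average is taken in the model $(\xi,h)$. The case $n=1$, $f=1$ thus says that, up to symmetry, the law of the overlap is insensitive to small perturbations.

We will approximate invariant monomials by elements of $\mcl Z$. Let $\P_N$ be the average of the two laws of $(g,\sigma^1,\sigma^2)$, under $\E\la\cdot\ra$ and under $\E\la\cdot\ra_{\xi,h}$. Let $\mcl D$ be the set $\{x\in\R^\sS:\nabla\xi(|x|)=0\}$ if $h=0$, and the empty set otherwise.

\begin{lemma}[Approximation by kernels]\label{l.dense}
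Suppose that along a subsequence, $R_{1,2}$ converges in law under $\P_N$ to some $R$. Let $\phi$ be an invariant monomial such that $\phi(R)=0$ almost surely on $\{R\in\mcl D\}$. Along a further subsequence, for every $\eta>0$ there is $k\in\mcl Z$ with
\[
\limsup_{N\to\infty}\int|\phi(R_{1,2})-k_{1,2}|\,\d\P_N\le\eta.
\]
\end{lemma}

\begin{proof}
\textit{Step~1.} We pass to the limit. Given countable $\mathbb Q$-vector spaces $\mcl K_s'\subset\mcl K_s$, define $\mcl Y_s'$ and $\mcl Z'$ as in \eqref{e.YZ}, with rational coefficients. By a countable iteration, we can choose these spaces so that $\mcl K_s'$ contains $R^s(\sigma,\sigma')$, $m_{N,s}(\sigma')$, and a kernel given by Lemma~\ref{l.sign} for each $y\in\mcl Y'_s$ and each rational $\eta>0$. Along a further subsequence, this countable family of bounded random variables converges jointly in law under $\P_N$. We realize the limit on a probability space $\Omega$, and keep the same names for the limit variables. By Lemma~\ref{l.mag}, the space $\mcl K'_s$ contains a nonzero constant if $h_s\neq0$. By Lemma~\ref{l.sign},
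\begin{equation}\label{e.inf}
\inf\big\{\E[|y|-ky]:\ k\in\mcl K_s',\ |k|\le1\big\}=0\qquad\text{for all }y\in\mcl Y_s'.
\end{equation}
It suffices to show that $\phi(R)$ is in the closure of $\mcl Z'$ in $L^2(\Omega)$.

\textit{Step~2.} We remove the event on which the kernels degenerate. Let $S$ be the random set of species $s$ such that some element of $\mcl K_s'$ is nonzero. At each point of $\Omega$, some element of $\mcl Y_s'$ is nonzero if and only if $\partial_s\xi(\one_S)>0$. By \eqref{e.inf}, the elements of $\mcl Y_s'$ vanish almost surely on $\{s\notin S\}$. Since $S$ also contains every $s$ with $h_s\ne0$, we get $T(S)\subset S$ almost surely.

This inclusion implies $T(T(S))=T(S)$. Indeed, $T$ is monotone, which gives one inclusion. Conversely, if $\partial_s\xi(\one_S)>0$, then $s\in S$, so $s$ occurs in a monomial of $\xi$ whose species all lie in $S$. All these species then lie in $T(S)$, and so $s\in T(T(S))$.

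Let $A=\{S=\sS\}$. By \eqref{e.nofixed}, we have $T(S)=\emptyset$ outside $A$. Hence, outside $A$, all the elements of $\mcl Z'$ vanish, and $R\in\mcl D$, so that $\phi(R)=0$. From now on we restrict all random variables to $A$, which we may assume has positive probability.

\textit{Step~3.} Let $\msf K_s$, $\msf Y_s$ and $\msf Z$ be the real vector spaces of \emph{bounded} random variables lying in the $L^2(A)$-closures of $\mcl K_s'$, $\mcl Y_s'$ and $\mcl Z'$. They have the following properties.
\begin{enumerate}
\item[(i)] If $\bn\in\mcl M$ and $\bn_s\ge1$, then every product with $(\bn-\be_s)_{s'}$ factors in $\msf K_{s'}$ for each $s'$ belongs to $\msf Y_s$. Also, $ky\in\msf Z$ for all $k\in\msf K_s$ and $y\in\msf Y_s$.
\item[(ii)] If $y\in\msf Y_s$ is almost surely nonzero, then $\sgn y\in\msf K_s$.
\end{enumerate}
To get (i), we pass to the closure one factor at a time, using that multiplication by a bounded variable is continuous on $L^2$. For (ii), we take $y_n\in\mcl Y'_s$ converging to $y$, and use \eqref{e.inf} to find $k_n\in\mcl K_s'$ with $|k_n|\le1$ and $\E[|y|-k_ny]\to0$. Then $k_n\to\sgn y$ in probability, and thus in $L^2$.

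Each species occurs in some monomial of $\xi$. At every point of $A$, some element of $\mcl Y_s'$ is therefore nonzero. Consider a uniformly convergent series of all the elements of $\mcl Y_s'$, with independent atomless coefficients. By Fubini's theorem, almost every choice of the coefficients gives an element of $\msf Y_s$ that is almost surely nonzero. By (ii), we can thus fix
\[
\chi_s\in\msf K_s\quad\text{with}\quad|\chi_s|=1.
\]
We write $\chi^\bn=\prod_s\chi_s^{\bn_s}$.

\textit{Step~4.} We show that
\begin{equation}\label{e.triple}
y_1\in\msf K_s\quad\text{and}\quad y_1y_2y_3\in\msf K_s\qquad\text{for all }y_1,y_2,y_3\in\msf Y_s.
\end{equation}
By (i), there is $e\in\msf Y_s$ with $|e|=1$. Let $y\in\msf Y_s$. For all but countably many $a\in\R$, the variable $y-ae$ is almost surely nonzero, so (ii) gives
\[
e\sgn(ey-a)=\sgn(y-ae)\in\msf K_s.
\]
On a bounded interval, the linear combinations of these functions $\sgn(\cdot-a)$ approximate every continuous function $\varphi$ uniformly. Hence $e\varphi(ey)\in\msf K_s$. In particular, $y$ and $y^3$ belong to $\msf K_s$, and \eqref{e.triple} follows by polarization.

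\textit{Step~5.} Let $s\ne s'$ occur in a common monomial $\bn\in\mcl M$, and set $e=\chi^{\bn-\be_s-\be_{s'}}$. By (i) and \eqref{e.triple}, we have $e\msf K_{s'}\subset\msf Y_s\subset\msf K_s$, and likewise $e\msf K_s\subset\msf K_{s'}$. Since $e^2=1$, this forces
\begin{equation}\label{e.equal}
e\msf K_{s'}=\msf Y_s=\msf K_s.
\end{equation}
Let $\msf B_s=\{kk':k,k'\in\msf K_s\}$. By \eqref{e.equal} and \eqref{e.connected}, this set does not depend on $s$, and we call it $\msf B$. It contains $1$. By \eqref{e.equal}, it is stable under multiplication thanks to \eqref{e.triple}, and it is contained in $\msf Z$ thanks to (i).

The variable $\chi^\bn$ only depends on $\bn$ modulo $2$, and the classes $\bn$ such that $\chi^\bn\in\msf B$ form a subspace of $(\Z/2\Z)^\sS$. This subspace contains each $\bn\in\mcl M$, since $\chi^\bn=\chi_s\chi^{\bn-\be_s}$ when $\bn_s\ge1$. It contains $\be_s$ when $h_s\neq0$, since then $1\in\msf K_s$. The group $\Gamma$ is the annihilator of these vectors. By duality, the subspace contains the exponent of every invariant monomial. Writing $\phi(x)=x^\bn$, we conclude that
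\[
\phi(R)=\chi^\bn\prod_s(\chi_sR^s)^{\bn_s}\in\msf B\subset\msf Z.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.gg}]
\textit{Step~1.} We prove \eqref{e.gg} when $\phi$ is an invariant monomial that satisfies the hypothesis of Lemma~\ref{l.dense} for every subsequential limit $R$. Starting from any subsequence, we extract a further one as in that lemma, and take $k$ for a given $\eta$. Let $(c_N)$ be given by Lemma~\ref{l.ggk}. Applying that lemma to the constant sequence, with $n=1$ and $f=1$, gives $c_N=\E\la k_{1,2}\ra_{\xi,h}+o(1)$. We apply it again to the given sequence, and then replace each $k_{1,l}$ by $\phi(R_{1,l})$. The left side of \eqref{e.gg} is then at most $4n\eta+o(1)$ in absolute value, and $\eta$ is arbitrary.

\textit{Step~2.} We show that for every approximating sequence, every subsequential limit $R$ of $R_{1,2}$ vanishes almost surely on $\{R\in\mcl D\}$. We may assume that $\mcl D\neq\emptyset$, so that $h=0$. Fix $s$ and let $Q(x)=\partial_s\xi(x^2)$. Each positive power of $Q$ is a locally uniformly convergent series of invariant monomials that vanish on $\mcl D$. By Step~1, the identity \eqref{e.gg} holds when $\phi$ is a continuous function of $Q$, for every approximating sequence.

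We apply this to the cavity system, along a further subsequence for which its overlap array converges to $(R^\circ_{l,l'})$. The array $(Q(R^\circ_{l,l'}))$ is positive semidefinite by the Schur product theorem, and is thus ultrametric by Theorem~\ref{t.pan}. Hence the relation $Q(R^\circ_{l,l'})>0$ is an equivalence relation on the replicas. For $l$ and $l'$ in different classes, we have $\partial_s\xi(R^\circ_{l,l'})=0$.

In Lemma~\ref{l.cavity}, changing the signs of the $Z^l$ on the class of $1$ therefore preserves their conditional law, and leaves $D$ unchanged. If $R^\circ_{1,2}\in\mcl D$, it reverses the sign of $\sinh Z^1\sinh Z^2$. Thus the signed measure $\E[R^s\one_{\{R\in\,\cdot\,\}}]$ vanishes on all Borel subsets of $\mcl D$, which means that $R^s=0$ almost surely on $\{R\in\mcl D\}$.

\textit{Conclusion.} By Step~2, the hypothesis of Step~1 holds for every nonconstant invariant monomial. The identity \eqref{e.gg} is trivial for constants. The general case follows by uniform approximation on $[-1,1]^\sS$.
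\end{proof}

\section{Proof of the main result}\label{s.proof}

\subsection{Convergence up to signs}
We first record a consequence of Proposition~\ref{p.gg} with $n=1$. Suppose that the models $(\xi_\delta,h_\delta)$ satisfy $\|\xi_\delta-\xi\|\to0$ and $h_\delta\to h$ as $\delta\to0$. Then, for every continuous invariant $\phi$,
\begin{equation}\label{e.stable}
\lim_{\delta\to0}\limsup_{N\to\infty}\big|\E\la\phi(R_{1,2})\ra_{\xi_\delta,h_\delta}-\E\la\phi(R_{1,2})\ra_{\xi,h}\big|=0.
\end{equation}
Otherwise, a diagonal choice of $\delta$ would give an approximating sequence violating \eqref{e.gg}.

\begin{lemma}[Convergence of the absolute overlaps]\label{l.abs}
The law of $R_{1,2}$ under $\E\la\cdot\ra_{\xi,h}$ converges to a measure $\nu$. There is $p\in\mcl Q^\sS$, depending only on $(\xi,h,\lambda)$, such that for every approximating sequence, $(|R_{l,l'}|)_{l\ne l'}$ converges in law to $(p(\alpha^l\wedge\alpha^{l'}))_{l\neq l'}$. If $\Gamma$ is trivial, the same holds without absolute values.
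\end{lemma}

\begin{proof}
A monomial of $R_{1,2}$ that is not invariant has mean zero in the model $(\xi,h)$, by symmetry. Let $x^\bn$ be invariant and nonconstant, and set $\xi_\delta=\xi+\delta^2x^\bn$. The function $\delta\mapsto F_N(\xi_\delta,h)$ is convex, with derivative
\[
\delta\big(\lambda_N^\bn-\E\la R_{1,2}^\bn\ra_{\xi_\delta,h}\big).
\]
Since these functions converge, $\E\la R_{1,2}^\bn\ra_{\xi_\delta,h}$ converges for all but countably many $\delta>0$. By \eqref{e.stable}, the sequence $\E\la R_{1,2}^\bn\ra_{\xi,h}$ is Cauchy, and its limit is determined by the function $F$. This gives the measure $\nu$, which depends on the partitions only through $\lambda$.

Let $(R_{l,l'})$ be a subsequential limit of the overlap array for an approximating sequence. Every function of $x^2$ is invariant. By Proposition~\ref{p.gg} and the Schur product theorem, Theorem~\ref{t.pan} applies to the array $((R_{l,l'})^2)$. So $(|R_{l,l'}|)_{l\ne l'}$ has the law of $(p(\alpha^l\wedge\alpha^{l'}))_{l\ne l'}$ for some $p\in\mcl Q^\sS$. By \eqref{e.gg} with $n=1$, the path $p_s$ is the quantile function of $|x_s|$ under $\nu$, so it is the same for all subsequences. If $\Gamma$ is trivial, then Theorem~\ref{t.pan} applies to $(R_{l,l'})$ itself, whose entries are therefore nonnegative.
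\end{proof}

\begin{lemma}[Critical point and positivity]\label{l.crit}
The path $p$ satisfies \eqref{e.crit}, and the measure $\nu$ is supported on $\Gamma\R_+^\sS=\{\eps x:\eps\in\Gamma,\ x\in\R_+^\sS\}$.
\end{lemma}

\begin{proof}
\textit{Step~1.} Suppose that $\Gamma$ is trivial. Then only \eqref{e.crit} needs a proof. Let $q=\frac12\nabla\xi(p)$ and $\hat p=\partial_q\psi(q)$. By Lemma~\ref{l.abs}, the overlap array of the cavity system converges to the array with off-diagonal entries $p(\alpha^l\wedge\alpha^{l'})$ and diagonal entries $\lambda$. In Lemma~\ref{l.cavity}, we can thus take $Z^l=\sqrt2w^{q_s}(\alpha^l)+\zeta^l$, where the $\zeta^l$ are independent centered Gaussians with variance $\partial_s\xi(\lambda)-2q_s(1)\ge0$. Averaging over $\zeta^l$ multiplies $\sinh$ and $\cosh$ by the same constant. Comparing with \eqref{e.dpsi}, we find that for every continuous $\phi$,
\[
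\int_0^1p_s\,\phi(p)=\int_0^1\hat p_s\,\phi(p).
\]
By \eqref{e.lip}, the path $\hat p_s$ is constant on each level set of the increasing path $p$. Hence $\hat p_s-p_s$ is a measurable function of $p$, and the display shows that it vanishes.

\textit{Step~2.} In general, let $\xi_\delta=\xi+\delta\sum_sx_s$, and choose $h_\delta\to h$ such that $F(\xi_\delta,\cdot)$ is differentiable at $h_\delta$. The model $(\xi_\delta,h_\delta)$ satisfies \eqref{e.connected} and \eqref{e.nofixed}, and its symmetry group is trivial. Let $p^\delta$ be its limit path. By \eqref{e.stable}, for every continuous invariant $\phi$,
\[
\lim_{\delta\to0}\int_0^1\phi(p^\delta)=\int\phi\,\d\nu.
\]
Taking for $\phi$ the distance to $\Gamma\R_+^\sS$ gives the claim on the support. Taking functions of $|x_s|$ shows that the quantile functions $p^\delta_s$ converge to $p_s$ in $L^1$. By Step~1, each $p^\delta$ solves \eqref{e.crit} for $(\xi_\delta,h_\delta)$. We pass to the limit using the continuity of $\partial_q\psi$ in $(q,h)$.
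\end{proof}

\subsection{Analysis of the signs}
From now on, $(R_{l,l'})$ is a subsequential limit of the overlap array under $\E\la\cdot\ra_{\xi,h}$.

\begin{lemma}[Absence of frustration]\label{l.frust}
For every $s\in\sS$, we have $R^s_{1,2}R^s_{1,3}R^s_{2,3}\ge0$ almost surely.
\end{lemma}

\begin{proof}
Let $r_{l,l'}=|R^s_{l,l'}|$, and let $\mcl F_n$ be generated by the signed array $(R^s_{l,l'})_{l,l'\le n}$. Fix $c>0$ such that $u=\P(r_{1,2}\le c)>0$, and let $A_n$ be the event that $r_{l,l'}\le c$ for all distinct $l,l'\le n$. On $A_n$, the events $\{r_{l,n+1}>c\}$, $l\le n$, are disjoint, since $r$ is ultrametric. By Proposition~\ref{p.gg}, in which $f$ may depend on the signs, each of them has conditional probability $(1-u)/n$ given $\mcl F_n$. Therefore
\[
\P(A_{n+1}\,|\,\mcl F_n)=u\,\one_{A_n}.
\]
It follows that the laws of $(R^s_{l,l'})_{l,l'\le n}$ under $\P(\,\cdot\,|\,A_n)$ are consistent in $n$. They define an infinite, exchangeable, positive semidefinite array whose off-diagonal entries lie in $[-c,c]$.

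By the Dovbysh--Sudakov theorem \cite[Theorem~1.7]{Pbook}, these entries can be represented as $x_l\cdot x_{l'}$, where the $x_l$ are independent samples from a random measure on a separable Hilbert space. Almost surely, each $x_l$ is the limit of a sequence of other samples, so $|x_l|^2\le c$. For $\eps\in\{-1,1\}$, we get
\[
\big((x_1-\eps x_2)\cdot x_3\big)^2\le2c\,(c-\eps\,x_1\cdot x_2).
\]
For the original array, this says that almost surely on $A_3$,
\[
\big(R^s_{1,3}-\eps R^s_{2,3}\big)^2\le2c\,\big(c-\eps R^s_{1,2}\big).
\]
This holds for all rational $c>0$ at once, since $A_3$ is a null event when $u=0$. By symmetry, we may assume that $r_{1,2}$ is the largest of $r_{1,2},r_{1,3},r_{2,3}$. Choosing $\eps$ with $\eps R^s_{1,2}=r_{1,2}$ and letting $c$ decrease to $r_{1,2}$, we obtain $R^s_{1,3}=\eps R^s_{2,3}$. The claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.main}]
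In view of Lemmas~\ref{l.abs} and~\ref{l.crit}, it remains to identify the signs. We construct by induction random elements $\gamma^l\in\Gamma$ such that
\begin{equation}\label{e.gauge}
R_{l,l'}=\gamma^l\gamma^{l'}|R_{l,l'}|\qquad\text{for all }l\ne l'.
\end{equation}
Let $\gamma^1$ be the identity, and suppose that \eqref{e.gauge} holds for $l,l'\le n$. By Lemma~\ref{l.abs}, the vectors $|R_{l,n+1}|$ are totally ordered, so some $l\le n$ maximizes all their coordinates. By Lemma~\ref{l.crit}, we can choose $\gamma^{n+1}\in\Gamma$ such that \eqref{e.gauge} holds for the pair $(l,n+1)$. Now let $l'\le n$ be different from $l$, and let $s$ be such that $R^s_{l',n+1}\neq0$. Then $R^s_{l,n+1}\ne0$ by the choice of $l$, and $R^s_{l,l'}\neq0$ by ultrametricity. Lemma~\ref{l.frust} gives
\[
\sgn R^s_{l',n+1}=\sgn R^s_{l,l'}\,\sgn R^s_{l,n+1}=\gamma^{l'}_s\gamma^{n+1}_s,
\]
which completes the induction.

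The Gibbs measure is invariant under $\Gamma$. If $(\eps^l)$ are independent and uniform on $\Gamma$, and independent of everything else, then $(R_{l,l'})$ thus has the same law as $(\eps^l\eps^{l'}R_{l,l'})$. The variables $\eps^l\gamma^l$ are independent and uniform on $\Gamma$, and independent of $(|R_{l,l'}|)$. By \eqref{e.gauge} and Lemma~\ref{l.abs}, every subsequential limit has the announced law.
\end{proof}

\section{The case of zero external field}\label{s.zero}

In this section, $h=0$. We write $\la p,q\ra_{L^2}=\int_0^1p\cdot q$ and
\begin{equation}\label{e.psistar}
\psi^*(p)=\sup_{q\in\mcl Q^\sS}\big\{\la p,q\ra_{L^2}-\psi(q)\big\},
\end{equation}
so that the functional maximized in \eqref{e.hopf} is $\frac12\int_0^1\xi(p)-\psi^*(p)$.

We use two properties of $\psi$, which refer to different linear structures. First, $\psi$ is convex on $\mcl Q^\sS$, by \cite[Corollary~2.3]{CIM26}. Second, the $s$-th term of $\psi$ is a strictly concave function of the \emph{law} of $q_s(U)$, where $U$ is uniform on $[0,1]$. This is the strict convexity of the Parisi functional \cite{AC}: on laws supported in a fixed compact interval, and after a rescaling of this interval, that term is $-\lambda_s$ times the Parisi functional of an SK model, plus an affine function.

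The function $\psi^*$ is convex and lower semicontinuous in $L^1$, and $\psi^*(0)=0$. Since $\psi(q)\le\sum_s\lambda_s\int_0^1q_s$, testing \eqref{e.psistar} with large multiples of $\one_{[u,1)}\be_s$ shows that $\psi^*(p)=+\infty$ unless $p_s\le\lambda_s$ for all $s$. Such paths form a compact subset of $L^1$, so the supremum in \eqref{e.hopf} is attained. We say that $q\in\mcl Q^\sS$ is \textbf{dual} to $p\in\mcl Q^\sS$ if it attains the supremum in \eqref{e.psistar}.

\begin{lemma}[Dual paths]\label{l.dual}
If $q$ is dual to $p$, then $p=\partial_q\psi(q)$. If $p$ is a maximizer in \eqref{e.hopf}, then $q=\frac12\nabla\xi(p)$ is dual to $p$.
\end{lemma}

\begin{proof}
In both cases, let $\hat p=\partial_q\psi(q)$. By \eqref{e.lip}, the path $q-\delta\hat p$ belongs to $\mcl Q^\sS$ for $\delta\in[0,\frac12]$, and hence so does $q+\delta(p-\hat p)$. If $q$ is dual to $p$, then differentiating at $\delta=0$ along this family gives $\la p-\hat p,p-\hat p\ra_{L^2}\le0$. This is the first claim.

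For the second claim, we compare $p$ with $p+\delta(\hat p-p)$. Using the convexity of $\psi^*$ and letting $\delta\to0$, we get
\[
\la q,\hat p-p\ra_{L^2}\le\psi^*(\hat p)-\psi^*(p).
\]
The convexity of $\psi$ gives $\psi^*(\hat p)=\la\hat p,q\ra_{L^2}-\psi(q)$. Hence $\psi^*(p)\le\la p,q\ra_{L^2}-\psi(q)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.unique}]
\textit{Step~1.} We prove uniqueness. Let $p^0$ and $p^1$ be maximizers, let $\iota$ be uniform on $\{0,1\}$ and independent of $U$, and set $P=p^\iota(U)$. Let $\bar p_s$ be the quantile function of $P_s$. Among all couplings of given laws on $\R_+$, the monotone coupling maximizes the expectation of each monomial, as one sees from the layer-cake formula. Therefore
\begin{equation}\label{e.mix1}
\int_0^1\xi(\bar p)\ge\E\xi(P)=\frac12\sum_{j=0}^1\int_0^1\xi(p^j).
\end{equation}

Let $q\in\mcl Q^\sS$. For each $s$, construct a random variable $Y_s$ such that $(P_s,Y_s)$ has the law of $(\bar p_s(U),q_s(U))$, and let $q^j_s$ be the quantile function of $Y_s$ given $\iota=j$. The law of $q_s(U)$ is then the average of the laws of $q^0_s(U)$ and $q^1_s(U)$. The same rearrangement inequality, now applied conditionally on $\iota$, and the concavity of $\psi$ in the laws give
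\begin{equation}\label{e.mix2}
\la\bar p,q\ra_{L^2}-\psi(q)\le\frac12\sum_{j=0}^1\big(\la p^j,q^j\ra_{L^2}-\psi(q^j)\big)\le\frac12\sum_{j=0}^1\psi^*(p^j).
\end{equation}
The first inequality is strict unless $q^0=q^1$.

By \eqref{e.mix1} and \eqref{e.mix2}, the path $\bar p$ is also a maximizer, and $\psi^*(\bar p)=\frac12\sum_j\psi^*(p^j)$. By Lemma~\ref{l.dual}, we can choose $q$ dual to $\bar p$. Both inequalities in \eqref{e.mix2} are then equalities. So $q^0=q^1$, and this path is dual to both $p^0$ and $p^1$. By Lemma~\ref{l.dual} again, $p^0=p^1$.

\textit{Step~2.} Assume \eqref{e.connected} and \eqref{e.nofixed}. Let $p^*$ be the maximizer, and let $p$ be the path of Theorem~\ref{t.main}. Fix $\phi(x)=x_s^{2n}$ with $n\ge1$. For $\delta\ge0$, let $\Lambda(\delta)$ and $p^{*,\delta}$ be the supremum and the maximizer in \eqref{e.hopf} for the covariance $\xi+\delta\phi$. Then
\[
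\frac\delta2\int_0^1\phi(p^*)\le\Lambda(\delta)-\Lambda(0)\le\frac\delta2\int_0^1\phi(p^{*,\delta}).
\]
By compactness, semicontinuity and Step~1, we have $p^{*,\delta}\to p^*$ in $L^1$ as $\delta\to0$. The right derivative of $\Lambda$ at $0$ is thus $\frac12\int_0^1\phi(p^*)$.

On the other hand, \eqref{e.hopf} and Gaussian integration by parts give
\[
\Lambda(\delta)-\Lambda(0)=\lim_{N\to\infty}\frac12\int_0^\delta\E\la\phi(R_{1,2})\ra_{\xi+a\phi,0}\,\d a.
\]
By \eqref{e.stable}, Fatou's lemma and Theorem~\ref{t.main}, the right derivative also equals $\frac12\int_0^1\phi(p)$. The bounded nonnegative variables $p_s(U)$ and $p^*_s(U)$ therefore have the same even moments, and hence the same law. Both paths are increasing and right-continuous, so $p_s=p_s^*$.
\end{proof}

\small
\begin{thebibliography}{99}

\bibitem{AL} P.~M. Aronow and P.~Lopatto. Overlap structure of mixed even $p$-spin models. Preprint, arXiv:2609.17442, 2026.

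\bibitem{ALdepth} P.~M. Aronow and P.~Lopatto. Replica symmetry breaking at arbitrary depth. Preprint, arXiv:2609.05317, 2026.

\bibitem{AC} A.~Auffinger and W.-K. Chen. The Parisi formula has a unique minimizer. \emph{Comm. Math. Phys.}, 335:1429--1444, 2015.

\bibitem{BGL} D.~Bakry, I.~Gentil, and M.~Ledoux. \emph{Analysis and geometry of Markov diffusion operators}. Springer, 2014.

\bibitem{BS} E.~Bates and Y.~Sohn. Crisanti--Sommers formula and simultaneous symmetry breaking in multi-species spherical spin glasses. \emph{Comm. Math. Phys.}, 394:1101--1152, 2022.

\bibitem{BM} J.~Boursier and J.-C. Mourrat. Free energy of non-convex multi-species Ising spin glasses with external fields. Preprint, arXiv:2610.18350, 2026.

\bibitem{Chen} H.-B. Chen. On free energy of non-convex multi-species spin glasses. \emph{ALEA Lat. Am. J. Probab. Math. Stat.}

\bibitem{CIM25} H.-B. Chen, V.~Issa, and J.-C. Mourrat. The convex structure of the Parisi formula for multi-species spin glasses. Preprint, arXiv:2508.06397, 2025.

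\bibitem{CIM26} H.-B. Chen, V.~Issa, and J.-C. Mourrat. Free energy of non-convex multi-species spin glasses with centered Ising spins. Preprint, arXiv:2606.16636, 2026.

\bibitem{CM25} H.-B. Chen and J.-C. Mourrat. On the free energy of vector spin glasses with nonconvex interactions. \emph{Probab. Math. Phys.}, 6:1--80, 2025.

\bibitem{CM24} H.-B. Chen and J.-C. Mourrat. Simultaneous replica-symmetry breaking for vector spin glasses. Preprint, arXiv:2411.14105, 2024.

\bibitem{CS} The convex structure of the Crisanti--Sommers formula for multi-species spin glasses. Preprint, arXiv:2612.07384, 2026.

\bibitem{EK} F.~Engler and J.~Ko. Synchronization of enriched spin glasses. Preprint, arXiv:2611.03587, 2026.

\bibitem{GG} S.~Ghirlanda and F.~Guerra. General properties of overlap probability distributions in disordered spin systems. Towards Parisi ultrametricity. \emph{J. Phys. A}, 31:9149--9155, 1998.

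\bibitem{Ho} F.-H. Ho. Convergence of the free energy of vector spin glasses with non-convex interactions. Preprint, 2026.

\bibitem{Pultra} D.~Panchenko. The Parisi ultrametricity conjecture. \emph{Ann. of Math. (2)}, 177:383--393, 2013.

\bibitem{Pbook} D.~Panchenko. \emph{The Sherrington--Kirkpatrick model}. Springer, 2013.

\bibitem{Pmulti} D.~Panchenko. The free energy in a multi-species Sherrington--Kirkpatrick model. \emph{Ann. Probab.}, 43:3494--3513, 2015.

\end{thebibliography}

\end{document}
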